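# Graded Betti numbers of licci ideals and homogeneous linkage

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ragusa and Zappalà characterized the graded Betti numbers of almost complete intersections of codimension three. We characterize, by a finite numerical test, the graded Betti numbers of all licci ideals of codimension three and of all Gorenstein licci ideals of codimension four. In every codimension the test characterizes the possible generator degrees, last shifts and Hilbert series. We also prove that every homogeneous licci ideal can be linked to a complete intersection by homogeneous regular sequences. The results hold over an algebraically closed field of any characteristic.

## 1. Introduction

Let $k$ be an algebraically closed field, let $N\ge c\ge3$, and let $R=k[X_1,\dots,X_N]$ be standard graded, with homogeneous maximal ideal $\mathfrak m$. A homogeneous ideal $I$ of height $c$ is *licci* if $I_{\mathfrak m}$ is in the linkage class of a complete intersection in $R_{\mathfrak m}$. It is *homogeneously licci* if the links can be made in $R$ with homogeneous regular sequences.

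### 1.1. Previous results

In codimension three, the graded Betti numbers of Gorenstein ideals were characterized by Diesel [Di], using [BE]. Those of almost complete intersections were characterized by Ragusa and Zappalà [RZ]; see also [Za]. Both classes are licci.

Guerrieri, Ni and Weyman [GNW1, GNW2] classified licci ideals of codimension three up to deformation, in characteristic zero. Over $\mathbb C$ they proved that every perfect ideal of codimension three with total Betti numbers
$$(1,5,6,2),\quad(1,5,7,3),\quad(1,5,8,4),\quad(1,6,7,2),\quad(1,7,8,2)\tag{1}$$
is licci. They also found restrictions on graded Betti tables, and one distinguished table for each deformation class [GNW3]. These results do not decide which tables occur. The difficulty is that a grading can force parameters of a generic ideal to vanish, and the height may then drop.

In arbitrary codimension, necessary conditions are due to Huneke and Ulrich [HU1] and, for several classes, to Huneke, Polini and Ulrich [HPU]. Koszul licci ideals are classified in [MMM].

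Licci and homogeneously licci were known to be equivalent in special cases, including monomial ideals of finite colength [HU2]. Links of least degree do not suffice in general [HMNU], nor do sequentially bounded links [Ke]. I know of no earlier proof of the general equivalence.

### 1.2. The numerical test

The *datum* of a perfect homogeneous ideal $I$ of height $c$ is $D=(a,b,K)$. Here $a=(a_1,\dots,a_n)$ lists the degrees of the minimal generators, $\bigoplus_{j=1}^tR(-b_j)$ is the last module in the minimal resolution of $R/I$, and $K(T)/(1-T)^N$ is the Hilbert series of $R/I$. We leave aside complete intersections and fix $n>c$ and $t\ge1$.

**The graph.** Let $\Gamma=\Gamma_{n,t}$ consist of the paths $1,2,\dots,n-1$ and $1',2',\dots,t'$, together with an edge from $c-1$ to $1'$. Write $y$ for the vertex $c$ and $z$ for the vertex $1'$.

Let $Q$ be the free abelian group on symbols $\alpha_i$, $i\in\Gamma$. For a formal expression $\nu=\omega-\sum m_i\alpha_i\in\omega+Q$, put $m_i(\nu)=m_i$ and
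$$\nu(i)=[i=1]-2m_i+\sum_{j\text{ adjacent to }i}m_j,\qquad s_i\nu=\nu-\nu(i)\alpha_i .$$
Here $[i=1]$ is $1$ if $i=1$ and $0$ otherwise. The $s_i$ generate the Weyl group $W$ of $\Gamma$. Put $\mathcal O=W\omega$.

**Words.** For a word $\mathbf i=(i_1,\dots,i_\ell)$ in the vertices, put $\mu_r=s_{i_{r+1}}\cdots s_{i_\ell}\omega$. The word is:

- *minimal* (for $\mu_0$) if $\mu_r(i_r)>0$ for $1\le r\le\ell$;
- *standard* if it is minimal and $\mu_0(i)\ge0$ for all $i\ne z$;
- *full* if every vertex occurs in it.

**Slopes.** Each vertex has a *slope* $e$ at a triple $(a,b,K)\in\mathbb Z^n\times\mathbb Z^t\times\mathbb Z[T^{\pm1}]$, and it transforms the triple as follows.

- At a vertex $i\le n-1$, the slope is $a_i-a_{i+1}$. Exchange $a_i$ and $a_{i+1}$.
- At a vertex $j'$ with $j\ge2$, the slope is $b_j-b_{j-1}$. Exchange $b_{j-1}$ and $b_j$.
- At $z$, the slope is $e=b_1-a_1-\dots-a_{c-1}$. Subtract $e$ from $a_c,\dots,a_n,b_2,\dots,b_t$, and subtract $2e$ from $b_1$. Replace $K$ by $\Pi-T^{-e}(\Pi-K)$, where $\Pi=\prod_{i<c}(1-T^{a_i})$.

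Starting from $D_0=D$, apply $i_1,\dots,i_\ell$ in turn to obtain $D_1,\dots,D_\ell$. Let $e_r$ be the slope of $i_r$ at $D_{r-1}$.

**A polynomial.** On the free $\mathbb Z[\theta^{\pm1}]$-module with basis $\mathcal O$, define invertible operators
$$H_i[\nu]=\begin{cases}(1-\theta)[\nu]+\theta[s_i\nu]&\text{if }\nu(i)>0,\\ [s_i\nu]&\text{if }\nu(i)\le0.\end{cases}$$
Form the element
$$H_{i_1}^{\pm1}\cdots H_{i_\ell}^{\pm1}[\omega],\tag{2}$$
where the $r$-th exponent is $+1$ if $e_r>0$ and $-1$ otherwise. Let $P(\theta)$ be the sum of its coefficients at those $\nu$ with $m_z(\nu)>0$.

### 1.3. New results

**Theorem A.** *A triple $D=(a,b,K)$, with all $a_i>0$, is the datum of a licci ideal of height $c$ in $R$ if and only if, for some ordering of $a$ and of $b$, there is a full standard word such that*

1. *the final triple $D_\ell$ has $a_1=0$ and $K=0$;*
2. *$P(\theta)\in\theta^c\,\mathbb Z[\theta]$.*

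*It suffices to test one minimal word for each $\mu_0$. Any word that passes has length at most $(2M+1)\binom{n+t}{2}$, where $M=n\binom{E+c}{c}$ and $E=(\max a_i)^c$. Thus the test is finite, and its outcome is independent of $k$ and of $N\ge c$.*

The proof also gives a graded structure theorem. Every such ideal is obtained from an explicit universal ideal, attached to a word that passes, by substituting forms of degrees $e_r$ for its variables, with zero substituted when $e_r\le0$.

**Theorem B.** *Every homogeneous licci ideal of $R$ is homogeneously licci.*

**Corollary C.** *Theorem A characterizes the full graded Betti tables of:*

- *all licci ideals of codimension three;*
- *all Gorenstein licci ideals of codimension four;*
- *for $k=\mathbb C$, all perfect ideals of codimension three with total Betti numbers in (1).*

*Proof.* In codimension three, $a$, $b$ and $K$ determine the one remaining free module. For a Gorenstein ideal of codimension four, the third module has shifts $b_1-a_i$, and $K$ then determines the second. The last assertion follows from the first and [GNW1, GNW2]. ∎

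The class treated in [RZ] is the case $c=3$, $n=4$. The class treated in [Di] is the case $c=3$, $t=1$. Our criterion is recursive rather than a closed list of inequalities, and the length bound is crude. It decides whether *some* licci ideal has a given table. A non-licci ideal can have the same table [Bo].

**Examples.** Let $c=3$, $(n,t)=(4,2)$, $\mathbf i=(1',2',2,3,1',2,1)$ and $K=(1-T)(1-T^2)^2$.

- For $a=(1,3,2,2)$ and $b=(4,5)$, the slopes are $(0,1,1,1,2,2,1)$ and $P=2\theta^3-\theta^5$. The word passes. This is the datum of $(X_3,X_1^3,X_1X_2,X_2^2)$.
- For $a=(1,4,2,2)$ and $b=(5,5)$, condition 1 still holds. The slopes are $(0,0,2,2,2,2,1)$ and $P=\theta^2+\theta^3-\theta^4$, so the word fails.

For the format $(1,5,6,2)$, the graph is $E_6$ and two words suffice. One is $(1',2,3,4,1,2',2,3,1',2,1)$, and the other is this word preceded by $(1',2,3,1,2',2)$.

**Sources of the method.** The graph, the representation used below, and the interpretation of linkage as an exchange of two arms are due to Guerrieri, Ni and Weyman. I claim no novelty for the ungraded, characteristic zero forms of the statements in §§2–4. They are proved here in the generality needed. Generic links come from [HU1]. Point counting with Hecke operators follows ideas of Deodhar and Dyer. The reduction to rank two in §6 resembles connectivity arguments for twin buildings, such as those of Mühlherr and Ronan. The main new steps are Propositions 9, 10 and 11.

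Throughout, the unit ideal has infinite height.

## 2. Vectors, positions and states

### 2.1. Standard facts

We use the following facts on Coxeter groups [BB] and Kac–Moody groups [Ti, Ma].

Write $\nu\ge\nu'$ if $\nu-\nu'$ is a nonnegative combination of the $\alpha_i$. Every $\nu\in\mathcal O$ satisfies $\nu\le\omega$. The minimal words for $\nu$ are the reduced words of the shortest $w\in W$ with $w\omega=\nu$. Denote their length by $|\nu|$. If $\nu(i)>0$, then $|s_i\nu|=|\nu|+1$.

Let $V$ be the usual $\mathbb Z$-form of the irreducible integrable module, for the Kac–Moody algebra of $\Gamma$, whose highest weight $\omega$ is the fundamental weight at the vertex $1$. Let $v$ be its highest weight vector. For $\nu\in\mathcal O$, the weight space $V_\nu=\mathbb Zv_\nu$ has rank one.

For each commutative ring $A$ and each vertex $i$, there is a natural homomorphism $\varphi_i:SL_2(A)\to GL(V\otimes A)$. Along a path with $m-1$ vertices, these extend to $SL_m(A)$. Let $G(A)$ be the group generated by the images of the $\varphi_i$. Put
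$$x_i(f)=\varphi_i\begin{pmatrix}1&f\\0&1\end{pmatrix},\quad x_{-i}(f)=\varphi_i\begin{pmatrix}1&0\\f&1\end{pmatrix},\quad \tau_i(f)=\varphi_i\begin{pmatrix}f&-1\\1&0\end{pmatrix}.$$
Write $\dot s_i=\tau_i(0)$, so that $\tau_i(f)=x_i(f)\dot s_i$. Write $\tau_{\mathbf i}(f)=\tau_{i_1}(f_1)\cdots\tau_{i_\ell}(f_\ell)$. If $\nu\in\mathcal O$ and $\nu(i)\ge0$, then $x_i(f)$ fixes $v_\nu$.

For a field $F$, the group $G(F)$ has Borel subgroups $B^\pm=\mathsf TU^\pm$. The torus $\mathsf T$ acts diagonally. The group $U^+$ acts unitriangularly and raises weights, while $U^-$ acts unitriangularly and lowers them. Moreover:

- **(F1)** $G(F)=\bigcup_{w\in W}U^-\dot wB^+$. If $\mathbf i$ is reduced, the coset $\tau_{\mathbf i}(f)B^+$ determines $f\in F^\ell$.
- **(F2)** $U^\pm=U_i^\pm\rtimes x_{\pm i}(F)$, where $U_i^\pm$ is normalized by $\mathsf T$ and by $\varphi_i(SL_2(F))$.

### 2.2. Coordinates and positions

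Put $\epsilon_i=\omega-\alpha_1-\dots-\alpha_{i-1}$ for $1\le i\le n$. Put $\epsilon_{ij}=\epsilon_i-\alpha_{1'}-\dots-\alpha_{j'}$ for $c\le i\le n$ and $0\le j\le t$. For $\xi\in V\otimes A$, let $p_i$ and $p_{ij}$ be its coordinates at these weights, and let $q_j=p_{cj}$. Define
$$\mathfrak a_j(\xi)=(p_1,\dots,p_j)\ \ (j\le c),\qquad I(\xi)=(p_1,\dots,p_n),\qquad J(\xi)=(p_1,\dots,p_c,q_1,\dots,q_t).$$

The weight spaces with $m_z=0$ form the standard representation of $SL_n$, and their coordinates generate $I$. Likewise $J$ corresponds to the condition $m_y=0$, the ideal $\mathfrak a_j$ for $j<c$ to $m_j=0$, and $\mathfrak a_c$ to $m_y=m_z=0$. Consequently $\varphi_i(SL_2(A))$ preserves each of these ideals unless $m_i$ occurs in its condition. Lower triangular automorphisms preserve all of them.

The two arms starting at $y$ and $z$ give a group $SL_{n-c+1}\times SL_{t+1}$. It acts on the matrix $(p_{ij})$ by row and column operations. Indeed, consider a monomial in the lowering operators that uses each of $1,\dots,c-1$ exactly once. It kills $v$ unless these operators are applied first, in that order. So the corresponding weight spaces are generated by $v_{\epsilon_c}$ and form the tensor product of the two standard representations.

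Exchanging these two arms identifies $\Gamma_{n,t}$ with $\Gamma_{c+t,n-c}$ and exchanges $I$ with $J$. We use this symmetry freely.

By (F1), the weights occurring in a vector $\xi\in G(F)v$ have a greatest element, which lies in $\mathcal O$. Call it the *position* $\operatorname{pos}\xi$. Note that $I(\xi)=0$ if and only if $m_z(\operatorname{pos}\xi)>0$.

**Lemma 1.** *Let $\xi\in G(F)v$.*

(a) *Write $\{\operatorname{pos}\xi,\,s_i\operatorname{pos}\xi\}=\{\nu^+,\nu^-\}$ with $\nu^+\ge\nu^-$. For $C\in SL_2(F)$, the position of $\varphi_i(C)\xi$ is $\nu^+$ or $\nu^-$. If these differ, it is $\nu^-$ for exactly one value in $\mathbb P^1(F)$ of the first row of $C$.*

(b) *If $p_1=\dots=p_{c-1}=0$, then $(p_{ij})$ has rank at most one.*

*Proof.* (a) By (F1) and (F2), up to a scalar $\xi=u\varphi_i(C_0)v_{\nu^+}$ with $u\in U_i^-$. So $\varphi_i(C)\xi$ has the same position as $\varphi_i(CC_0)v_{\nu^+}$. This is $\nu^+$ if the upper left entry of $CC_0$ is nonzero, and $\nu^-$ otherwise.

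(b) Otherwise, row and column operations give $p_{c,0}=0$ and $p_{c+1,0}\,p_{c,1}\ne0$. The position then lies above both $\epsilon_{c+1,0}$ and $\epsilon_{c,1}$, so it is one of $\epsilon_1,\dots,\epsilon_c$. But all these coordinates vanish. ∎

### 2.3. Gradings

A *degree function* is an affine map $\delta:\omega+Q\to\mathbb Z$. We also write $\delta$ for its linear part. Degree functions correspond bijectively to pairs $(a,b)$ by
$$a_i=\delta(\epsilon_i),\qquad b_j=a_1+\dots+a_c-\delta(\epsilon_{cj})\quad(j\ge1).\tag{3}$$
Direct substitution shows that $\delta(\alpha_i)$ is the slope at $i$, and that $\delta\mapsto\delta s_i$ is the operation on $(a,b)$ defined in §1.2. Hence
$$e_r=\delta(\beta_r),\qquad\text{where }\beta_r=s_{i_1}\cdots s_{i_{r-1}}\alpha_{i_r}.$$
The entry $a_1$ of $D_\ell$ is $\delta(\mu_0)$.

Over a graded ring, an operator is *homogeneous from $\delta$ to $\delta'$* if its entries from weight $\nu$ to weight $\nu'$ have degree $\delta'(\nu')-\delta(\nu)$.

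**Lemma 2.** *Suppose that $(i,i_1,\dots,i_\ell)$ is a reduced word. There are polynomials $\phi_r\in\mathbb Z[h,f_1,\dots,f_\ell]$ such that*
$$x_i(h)\tau_{\mathbf i}(f)v=\tau_{\mathbf i}(\phi(h,f))v,\qquad\phi(h,0)=0,\qquad\phi(-h,\phi(h,f))=f.$$
*For any $\delta$, if $\deg h=\delta(\alpha_i)$ and $\deg f_r=\delta(\beta_r)$, then $\phi_r$ is homogeneous of degree $\delta(\beta_r)$.*

*Proof.* Work over $A=\mathbb Z[h,f]$ and its fraction field. Let $u\in U^+\cap G(A)$ and $g\in A$. By (F2), $ux_j(g)=x_j(g')u_1$ with $u_1\in U_j^+$. Therefore
$$u\tau_j(g)=\tau_j(g')u',\qquad u'=\dot s_j^{-1}u_1\dot s_j\in U^+.$$
Choose a weight $\nu$ from §2.2 with $\nu(j)=1$. Up to sign, $g'$ is the entry of $ux_j(g)$ from $\nu-\alpha_j$ to $\nu$. So $g'\in A$ and $u'\in G(A)$, and homogeneity is preserved.

Iterating gives $x_i(h)\tau_{\mathbf i}(f)\in\tau_{\mathbf i}(\phi)U^+$, which proves the first identity. Since the longer word is reduced, $x_i(h)\tau_{\mathbf i}(0)\in\tau_{\mathbf i}(0)U^+$. The other two identities now follow from the uniqueness in (F1). ∎

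A *weighted ring* $A$ is a polynomial ring over $k$, with finitely many variables of arbitrary integer degrees, localized at the degree zero polynomials with nonzero constant term. Let $\mathfrak n$ be the ideal of the variables. Every homogeneous element outside $\mathfrak n$ is a unit of degree zero. Equalities and heights of homogeneous ideals can be checked in $A_{\mathfrak n}$. The ring $R$ is a weighted ring, and so is $A_{\mathfrak n}$ with all degrees zero.

An *$i$-move* replaces a pair $(\xi,\delta)$ by $(\varphi_i(C)\xi,\delta')$. Here $C\in SL_2(A)$ and, with $e=\delta'(\alpha_i)$, one of the following holds:

- $\delta'=\delta$, and the entries of $C$ have degrees $\left(\begin{smallmatrix}0&e\\-e&0\end{smallmatrix}\right)$;
- $\delta'=\delta s_i$, and the entries of $C$ have degrees $\left(\begin{smallmatrix}e&0\\0&-e\end{smallmatrix}\right)$.

The operator $\varphi_i(C)$ is then homogeneous from $\delta$ to $\delta'$. Inverses and composites of $i$-moves are $i$-moves.

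A *state* is a pair obtained by finitely many moves from a pair $(v,\delta_0)$ with $\delta_0(\omega)=0$. Its coordinates of weight $\nu$ have degree $\delta(\nu)$. We often omit $\delta$, and we write $\xi(0)$ for $\xi$ modulo $\mathfrak n$. Over $A_{\mathfrak n}$ we always take $\delta=0$, so every vector in $G(A_{\mathfrak n})v$ is a state.

We may enlarge $n$ and $t$. The old module $V$ is the sum of those weight spaces of the new one that involve no new roots. A state remains a state, its new coordinates are zero, and $\delta$ may be extended arbitrarily.

**Lemma 3 (normal form).** *Let $(\xi,\delta)$ be a state over $A$, and let $\mathbf i$ be any minimal word for $\mu=\operatorname{pos}\xi(0)$. Then $\delta(\mu)=0$ and*
$$\xi=g\,\tau_{\mathbf i}(f)v,$$
*where $g\in G(A)$ is lower triangular and $f_r\in\mathfrak n$ is homogeneous of degree $e_r$.*

*Proof.* Let $F$ be the fraction field of $A$. We first find such an expression in which $\mathbf i$ is a reduced word of some $w\in W$, and $g\in B^-(F)\cap G(A)$ is homogeneous from $\delta$ to $\delta$. The choice of reduced word does not matter. Indeed, factors at distinct nonadjacent vertices commute, and at adjacent vertices
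$$\tau_i(f_1)\tau_j(f_2)\tau_i(f_3)=\tau_j(f_3)\tau_i(f_1f_3-f_2)\tau_j(f_1).$$

We use induction on the number of moves. Apply an $i$-move $\varphi_i(C)$ to such an expression. By (F2), write $g=u\,\mathsf t\,x_{-i}(h)$ with $u\in U_i^-$ and $\mathsf t\in\mathsf T$. Consider the block of $g$ on the weights $\nu,\nu-\alpha_i$, where $\nu\in\mathcal O$ and $\nu(i)=1$. Its diagonal entries are units of $A$. It follows that $\alpha_i(\mathsf t)$ is a unit of degree zero and that $h\in A$ has degree $-\delta(\alpha_i)$. Hence
$$\varphi_i(C)g=g_1\varphi_i(C_1),\qquad\varphi_i(C_1)=\mathsf t^{-1}\varphi_i(C)\,\mathsf t\,x_{-i}(h),$$
where $C_1$ defines an $i$-move and $g_1\in B^-(F)\cap G(A)$ is homogeneous.

If $s_iw$ is shorter than $w$, choose $\mathbf i$ to begin with $i$ and absorb its first factor into $C_1$. We may thus assume that $s_iw$ is longer than $w$. There are two cases.

- The upper left entry of $C_1$ is a unit. Then $\varphi_i(C_1)$ is a lower triangular element times some $x_i(h')$, and Lemma 2 restores the required form.
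- The upper left entry lies in $\mathfrak n$. Then the upper right entry is a unit, and $\varphi_i(C_1)$ is a lower triangular element times $\tau_i(f_0)$ with $f_0\in\mathfrak n$. This is the required form for $s_iw$.

Since homogeneous units have degree zero, $C_1$ preserves the degree function in the first case and composes it with $s_i$ in the second. So all factors have the required degrees.

Reduction modulo $\mathfrak n$ gives $w\omega=\mu$. The coordinate of $\xi$ at $\mu$ is a unit, so $\delta(\mu)=0$. Finally, $w$ has a reduced word consisting of the given minimal word followed by letters different from $1$. The factors belonging to those letters fix $v$ and can be dropped. ∎

If $\mu(i)<0$ for some $i\ne z$, the move $\dot s_i$ raises the position by Lemma 1 and preserves $I$. Repeating this and applying Lemma 3 gives:

**(N)** *For every state $\xi$ there is a state $\zeta=\tau_{\mathbf i}(f)v$, with $\mathbf i$ standard and all $f_r\in\mathfrak n$, such that $I(\zeta)=I(\xi)$. Any minimal word for the resulting weight $\mu_0$ may be used.*

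## 3. The universal ideals

**Lemma 4.** *Let $\mathbf i$ be any word, and let $\xi=\tau_{\mathbf i}(f)v$ over the polynomial ring $S=k[f_1,\dots,f_\ell]$.*

(a) *We have $\operatorname{ht}\mathfrak a_j\ge j$ for $j\le c$. For $j<c$, the ideal $\mathfrak a_j$ is prime or the unit ideal.*

(b) *Each of $I$ and $J$ is perfect of height $c$ or is the unit ideal. Moreover $\mathfrak a_c:I=J$ and $\mathfrak a_c:J=I$.*

*Proof.* For the empty word all these ideals are unit ideals. We pass from $\xi$ to $\xi'=\tau_i(f)\xi$, where $f$ is a new variable.

Suppose $i<c$. Only $\mathfrak a_i$ changes, and it becomes $(\mathfrak a_{i-1},fp_i-p_{i+1})$. We may assume that $B=S/\mathfrak a_{i-1}$ is nonzero, hence a domain. By (a), $p_i\neq0$ in $B$ and $p_{i+1}$ is a nonzerodivisor modulo $p_i$. So $B[f]/(fp_i-p_{i+1})\cong B[p_{i+1}/p_i]$ is a domain, and the height is as claimed.

Suppose $i=y$. Then $I$ and $\mathfrak a_1,\dots,\mathfrak a_{c-1}$ do not change. We may assume that $B=S[f]/\mathfrak a_{c-1}$ is a domain. Both $p_c$ and $p_c'=fp_c-p_{c+1}$ are nonzero in $B$, which gives (a). Lemma 1(b), over the fraction field of $B$, gives
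$$J(\xi')B=(p_c'/p_c)\,J(\xi)B.\tag{4}$$
For any nonzero $g\in IB$ we have $gB:_BIB=g(IB)^{-1}$. Thus (4) shows that $J(\xi')=\mathfrak a_c(\xi'):I$. The rest of (b) follows from the theorem of Peskine and Szpiro [PS]: linking a perfect ideal by a maximal regular sequence gives a perfect ideal or the unit ideal, and linking again returns the original ideal.

The case $i=z$ is symmetric. The remaining vertices change none of the ideals. ∎

We use the following standard fact [BV, Theorem 3.5]. Let a perfect module of grade $c$ have a free resolution of length $c$. This resolution stays acyclic under any base change to a Noetherian ring in which the annihilator generates an ideal of grade at least $c$. We call this *generic perfection*.

**Lemma 5.** *Let $\xi$ be a state over a weighted ring $A$.*

(a) *If $\operatorname{ht}\mathfrak a_c(\xi)\ge c$, then $\mathfrak a_c:I=J$ and $\mathfrak a_c:J=I$.*

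(b) *Let $g_1,\dots,g_c\in I(\xi)$ be homogeneous. After enlarging $n$, moves at vertices other than $z$ give a state with $p_i=\pm g_i$ for $i\le c$.*

*Proof.* (a) Localize at $\mathfrak n$. Over a local ring, every element of $\varphi_i(SL_2)$ is a product of elements $\tau_i(f)$. So $\xi$ is a specialization of a vector from Lemma 4. Localize $S$ at the contraction of $\mathfrak n$. If one of the ideals is the unit ideal, the assertion follows at once from Lemma 4.

Otherwise, recall from [PS] how the link of a perfect ideal is computed. It is generated by the regular sequence together with the entries of the last comparison map from the Koszul complex to the resolution. By generic perfection, this description commutes with the specialization.

(b) Add $c$ zero coordinates, with the degrees of the $g_i$. Elementary row operations turn them into the $g_i$. A signed permutation brings them to the first $c$ places. ∎

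Let $\mathbf i$ be a nonempty standard word. Its first letter is $z$, because $\mu_0(i_1)<0$. By minimality, the letters of each nonempty suffix form a connected subgraph containing $1$. So the letters of $\mathbf i$ are $1,\dots,n_0-1$ and $1',\dots,t_0'$, for some $n_0\ge c$ and $t_0\ge1$.

Grade $S$ by $Q$, with $\deg f_r=\beta_r$. The $\beta_r$ are positive roots, so minimal graded resolutions exist. The coordinates of $\xi=\tau_{\mathbf i}(f)v$ of weight $\nu$ have degree $\nu-\mu_0$.

**Lemma 6.** *In this situation $p_1,\dots,p_{n_0}$ minimally generate $I(\xi)$, and $S/I(\xi)$ has type $t_0$. Suppose also that $\mathbf i$ is full and $\delta(\mu_0)=0$. Applying $\delta$ to the shifts of the minimal resolution gives the datum $(a,b,K)$, where $(a,b)$ is given by (3) and $K$ is the unique Laurent polynomial that becomes $0$ in $D_\ell$.*

*Proof.* Clearly $p_i=0$ for $i>n_0$ and $q_j=0$ for $j>t_0$.

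We claim that $p_i\ne0$ for $i\le n_0$. Mark the leftmost letter $i-1$, then the first letter $i-2$ to its right, and so on down to $1$. This is possible because the letters of each suffix are connected. Now choose values for the variables from right to left. The only vertex at which $\epsilon_m$ is negative is $m-1$. So by Lemma 1(a) we can keep the position fixed at each unmarked letter, and pass from $\epsilon_m$ to $\epsilon_{m+1}$ at the marked letter $m$. The final position is $\epsilon_i$, which proves the claim. Symmetrically, $q_j\ne0$ for $j\le t_0$.

These nonzero polynomials have distinct $Q$-degrees, so they are linearly independent over $k$.

Each $\beta_r$ pairs negatively with $\mu_0$. As the word is standard, $\beta_r$ therefore involves $\alpha_z$. Grade $S$ by the coefficient of $\alpha_z$. Then all variables have positive degree, all $p_i$ have degree $m_z(\mu_0)>0$, and all $q_j$ have degree one less. Hence the nonzero $p_i$ minimally generate $I$, and the nonzero $q_j$ minimally generate $J/\mathfrak a_c$. The isomorphism
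$$\operatorname{Ext}^c_S(S/I,S)\cong(J/\mathfrak a_c)(a_1+\dots+a_c)$$
gives the type and the last shifts.

It remains to compute $K$. Remove the letters of the word one at a time, from the left. A letter other than $z$ does not change $I$. At a letter $z$, the analogue of (4) shows that the two modules $I/\mathfrak a_{c-1}$ are isomorphic up to a shift by the slope $e$. So removing this letter multiplies $\Pi-K$ by $T^{-e}$. If $\mathfrak a_{c-1}$ is the unit ideal, then $\Pi=K=0$ and the formula still holds. At the end the ideal is the unit ideal, so $K=0$. Each step is invertible, which gives uniqueness. ∎

## 4. Every homogeneous licci ideal comes from a state

For an ideal $L$ of $A_{\mathfrak n}$, let $d(L)$ be the least number of links, by regular sequences of length $c$, needed to reach the unit ideal. Here a complete intersection is regarded as linked to the unit ideal. Thus $L$ is licci of height $c$ exactly when $0<d(L)<\infty$.

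**Lemma 7.** *If $d(L)<\infty$, then $L=I(\xi)$ for a state $\xi$ over $A_{\mathfrak n}$, for some $n$ and $t$.*

*Proof.* Start with $v$ and follow the chain of links backwards, using Lemma 5 and the symmetry between $I$ and $J$. ∎

Let $W_z$ be the finite group generated by the $s_i$ with $i\ne z$, and define $W_y$ similarly. Let $d_z(\mu)$ be the least $r$ such that
$$\mu\in W_zW_yW_z\cdots\omega\qquad(r+1\text{ factors}).$$
Define $d_y$ symmetrically.

Such a product of subgroups consists of the products of all subwords of a concatenation of reduced words of longest elements. By the subword property, $d_y$ and $d_z$ are therefore monotone in the Bruhat order on $\mathcal O$, and they do not change when $\Gamma$ is enlarged.

The orbit $W_z\mu$ has a unique element $\mu^*$ with $\mu^*(i)\ge0$ for all $i\ne z$. It is the greatest element of the orbit for $\le$, and the least for the Bruhat order. Hence
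$$d_y(\mu^*)\le d_z(\mu)-1\quad\text{if }d_z(\mu)>0.\tag{5}$$

**Lemma 8.** *Let $\xi$ be a state over $A_{\mathfrak n}$, and let $\mu=\operatorname{pos}\xi(0)$. If $\operatorname{ht}I(\xi)\ge c$, then $d(I(\xi))=d_z(\mu)$. The same holds for $J$ and $d_y$.*

*Proof.* We prove by induction on $r$, for $I$ and $J$ together, that one side is at most $r$ if and only if the other is. For $r=0$, both conditions say that some $p_i$ is a unit. So assume that $r>0$ and that $I(\xi)$ is proper.

Suppose $d(I(\xi))\le r$. By Lemma 5, the first link in a shortest chain is $J(\xi')$ for a state $\xi'$ whose position $\mu'$ at the origin lies in $W_z\mu$. By induction $d_y(\mu')\le r-1$. Hence $d_z(\mu)\le r$.

Suppose $d_z(\mu)\le r$. Apply a general element $\gamma$ of the group $SL_n(k)\times SL_t(k)$ belonging to $\Gamma\setminus\{z\}$. The first $c$ coordinates of $\gamma\xi$ form a regular sequence. The position of $\gamma\xi(0)$ is $\mu^*$, because this is an open condition on $\gamma$ and a suitable product of elements $\dot s_i$ satisfies it. By (5) and induction, $d(J(\gamma\xi))\le r-1$. Now apply Lemma 5(a). ∎

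**Proposition 9.** *Let $L$ be a homogeneous ideal of a weighted ring $A$, with $d(L_{\mathfrak n})<\infty$. Then $L=I(\xi)$ for a state $\xi$ over $A$.*

*Proof.* We use induction on $r=d(L_{\mathfrak n})$, for all weighted rings at once. If $r=0$, take $\xi=v$. Let $r>0$.

By Lemma 7 and (N), $L_{\mathfrak n}=I(\zeta)$ for an ungraded state $\zeta=\tau_{\mathbf i}(f)v$ with $\mathbf i$ standard and $\zeta(0)=\pm v_{\mu_0}$. By Lemma 6 and generic perfection, $p_1,\dots,p_{n_0}$ give a basis of the vector space $\overline L=L/\mathfrak nL$.

Let $\Lambda\subset\overline L$ be a subspace of dimension $c$. Choose a local extension $A'=A[Z]_{(\mathfrak n,Z)}$, where $Z$ is a finite set of variables, and a regular sequence $g_1,\dots,g_c\in LA'$ lifting a basis of $\Lambda$. Such a sequence exists. If the $g_i^0$ are any lifts and the $h_j$ generate $L$, take
$$g_i=g_i^0+\sum_jZ_{ij}h_j.\tag{6}$$
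After a translation of the $Z_{ij}$, these are generic linear combinations of the $h_j$, so they form a regular sequence. Define
$$\psi(\Lambda)=d\big((g_1,\dots,g_c):LA'\big).$$

We check that $\psi$ is well defined. After multiplying $g_1$ by a unit, choose $\gamma\in SL_{n_0}(A')$ such that the first $c$ coordinates of $\gamma\zeta$ are the $g_i$. Lemmas 5 and 8 give
$$\psi(\Lambda)=d_y\big(\operatorname{pos}(\gamma(0)v_{\mu_0})\big).\tag{7}$$
The subspace $\Lambda$ determines $\gamma(0)$ up to left multiplication by a block lower triangular matrix, with blocks of sizes $c$ and $n_0-c$. Such a matrix is a product of lower triangular matrices and of elements $\varphi_i(C)$ with $i\ne y$. It changes the position only within its $W_y$-orbit. So (7) depends only on $\Lambda$.

Consider the subset $\Omega=\{\Lambda:\psi(\Lambda)\le r-1\}$ of the Grassmannian. It has three properties.

- It is nonempty. Take $\gamma(0)=1$ in (7), and use (5) and Lemma 8.
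- It is stable under a Borel subgroup of $GL(\overline L)$. This follows from (7), since upper triangular matrices preserve the line $kv_{\mu_0}$.
- It is stable under the action of $k^*$ given by the grading. Indeed, this action comes from automorphisms of $A$ that preserve $L$ and $\mathfrak n$, and the definition of $\psi$ is intrinsic.

The stabilizer of $\Omega$ contains a Borel subgroup, so it is a parabolic subgroup. The image of $k^*$ therefore lies in a maximal torus of a Borel subgroup that stabilizes $\Omega$. Every orbit of this Borel subgroup on the Grassmannian contains a fixed point of the torus. Hence $\Omega$ contains a graded subspace $\Lambda$.

For this $\Lambda$, choose the $g_i^0$ and $h_j$ in (6) homogeneous, and put $\deg Z_{ij}=\deg g_i^0-\deg h_j$. Let $A''$ be the resulting weighted ring. The ideal $L'=(g_1,\dots,g_c):LA''$ is homogeneous, and its localization satisfies $d\le r-1$. By induction and symmetry, $L'=J(\xi')$ for a state $\xi'$ over $A''$. By Lemma 5,
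$$LA''=(g_1,\dots,g_c):L'=I(\xi'')$$
for another state $\xi''$. Setting $Z=0$ gives the required state over $A$. ∎

## 5. Proof of Theorem A

Fix a minimal word $\mathbf i$ and a degree function $\delta$. Let $\mathbb A^+\subset\mathbb A^\ell_{\mathbb Z}$ be the coordinate subspace on which $f_r=0$ whenever $e_r\le0$. Let $Y\subset\mathbb A^+$ be the subscheme defined by $I(\tau_{\mathbf i}(f)v)$.

**Proposition 10.** *The codimension of $Y_k$ in $\mathbb A^+_k$ equals the order of $P(\theta)$ at $\theta=0$.*

*Proof.* Choose $f$ uniformly in $\mathbb A^+(\mathbb F_q)$, and put $\xi=\tau_{\mathbf i}(f)v$. Let
$$\Delta=\sum_\nu\Pr(\operatorname{pos}\xi=\nu)\,[\nu].$$
We prove by induction on $\ell$ that $\Delta$ is the element (2) evaluated at $\theta=1/q$. This is clear for $\ell=0$.

The first rows of the identity matrix and of the $q$ matrices defining $\tau_i(h)$, $h\in\mathbb F_q$, represent the points of $\mathbb P^1(\mathbb F_q)$ once each. By Lemma 1(a), applying $\tau_i(h)$ with an independent uniform $h$ therefore applies $H_i$ to the distribution of positions.

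Write $i=i_1$ and $\xi=\tau_i(f_1)\xi'$. Let $\Delta'$ be the distribution for $\xi'$, whose degree function is $\delta s_i$. If $e_1>0$, then $\Delta=H_i\Delta'$.

If $e_1\le0$, then $\xi=\dot s_i\xi'$. The vector $\tau_i(h)\xi=\dot s_i^{\,2}x_i(h)\xi'$ has the same position as $x_i(h)\xi'$. Apply Lemma 2 to $\xi'$, with $\deg h=-e_1\ge0$. Set the variables $f_r$ of nonpositive degree equal to zero. Since $\phi(h,0)=0$, every remaining monomial of $\phi$ has positive degree. So the components of $\phi$ of nonpositive degree vanish.

Thus, for each $h$, the map $\phi(h,\cdot)$ permutes the allowed parameter values for $\xi'$. It follows that $x_i(h)\xi'$ also has distribution $\Delta'$. Hence $H_i\Delta=\Delta'$, which completes the induction.

We have shown that $\#Y(\mathbb F_q)=P(1/q)\,\#\mathbb A^+(\mathbb F_q)$ for every prime power $q$. The Lang–Weil estimates give the assertion in every positive characteristic. The generic fibre of $Y$ over $\mathbb Z$ has the same dimension as almost all closed fibres, which gives it in characteristic zero. ∎

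**Necessity.** Let $L\subset R$ be licci with datum $D$. By Proposition 9 and (N), we have $L=I(\tau_{\mathbf i}(f)v)$ for a standard word in some graph. Here $\delta(\mu_0)=0$, and $f_r\in\mathfrak m$ has degree $e_r$. Any minimal word for $\mu_0$ may be used.

By generic perfection, the minimal resolution in Lemma 6 specializes to the minimal resolution of $R/L$. So the letters of $\mathbf i$ form exactly the graph $\Gamma_{n,t}$, where $n$ and $t$ are the number of generators and the type of $L$. Restrict to this graph. The word is then full, and Lemma 6 gives condition 1.

Since $f_r=0$ when $e_r\le0$, the forms $f_r$ define a map $k^N\to\mathbb A^+_k$ that preserves the origin. The preimage of $Y_k$ has codimension $c$. Every component of $Y_k$ contains the origin, because its ideal is homogeneous for a positive grading. Under a map of smooth varieties, a nonempty preimage of an irreducible subvariety has codimension at most that of the subvariety. Hence $\operatorname{codim}Y_k\ge c$, and Proposition 10 gives condition 2.

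**Sufficiency.** Suppose a word passes the test. Choose general forms $f_r$ of degree $e_r$ when $e_r>0$, and put $f_r=0$ otherwise. At each point of $k^N\setminus0$, evaluation is a surjective linear map from the space of these choices to $\mathbb A^+_k$. By Proposition 10, $\operatorname{codim}Y_k\ge c$. Counting dimensions in the incidence variety, and using $N\ge c$, shows that $L=I(\tau_{\mathbf i}(f)v)$ has height at least $c$.

The ideal $L$ is proper, since $m_z(\mu_0)>0$. By generic perfection, Lemma 6 and condition 1, it is perfect of height $c$ with datum $D$. It is licci by Lemma 8.

**The bound.** Suppose $\mathbf i$ passes. Carry out the preceding construction with $N=c$, and put $\xi=\tau_{\mathbf i}(f)v$. The ideal $I(\xi)$ contains a regular sequence of $c$ forms of degree $\max a_i$, so its colength is at most $E$.

For $u\in k^\ell$, consider the following state over $R_{\mathfrak m}$:
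$$\xi^u=x_{i_\ell}(u_\ell)\cdots x_{i_1}(u_1)\,\xi.$$
Let $k^r\subset k^\ell$ be the subspace of the first $r$ coordinates. For general $u\in k^r$, Lemma 1 gives $\operatorname{pos}\xi^u(0)=\mu_r$. By semicontinuity, we also have $\dim_kR/(I(\xi^u)+\mathfrak m^{E+1})\le E$ for such $u$. By Nakayama's lemma, $I(\xi^u)_{\mathfrak m}$ then contains $\mathfrak m^E$. So this local ideal is determined by its $n$ generators modulo $\mathfrak m^{E+1}$.

The coefficients of these truncations define a morphism $\pi:k^\ell\to k^M$. The closures of the sets $\pi(k^r)$ form an increasing chain of irreducible varieties, with at most $M$ strict inclusions. If the closures for $r$ and $r+1$ agree, then the images of the two sets of general points meet. Lemma 8 then gives $d_z(\mu_r)=d_z(\mu_{r+1})$. In any case these two numbers differ by at most $2$, because every $s_i$ lies in $W_z$ or $W_y$.

Since $d_z(\mu_\ell)=0$, we obtain $d_z(\mu_0)\le2M$. Elements of $W_z\cong S_n\times S_t$ and of $W_y\cong S_{c+t}\times S_{n-c}$ have length at most $\binom{n+t}2$. Therefore $\ell=|\mu_0|\le(2M+1)\binom{n+t}{2}$. This proves Theorem A. ∎

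## 6. Proof of Theorem B

All states in this section are over $R$. For $0\le j\le c$, call a state *$j$-good* if $\operatorname{ht}\mathfrak a_m\ge m$ for all $m\le j$. Call it *good* if it is $c$-good. A *path* is a sequence of states in which consecutive terms differ by a move.

**Proposition 11.** *If two good states are joined by a path, then they are joined by a path of good states.*

*Proof.* For a state $\xi$ and $\nu\in\mathcal O$, let $\kappa_\xi(\nu)$ be the codimension of the locally closed set
$$\{x\in k^N\setminus0:\operatorname{pos}\xi(x)=\nu\}.$$
Only finitely many of these sets are nonempty, and the empty set has infinite codimension. The elements of $\mathcal O$ of length less than $c$ are $\epsilon_1,\dots,\epsilon_c$, with $|\epsilon_m|=m-1$. Since $N\ge c$, a state is $j$-good if and only if $\kappa_\xi(\nu)\ge\min(|\nu|,j)$ for all $\nu$.

**Step 1: general moves.** Call an $i$-move *ascending* if its target degree function $\delta'$ satisfies $e=\delta'(\alpha_i)\ge0$. This target is determined by the source and by $i$. The matrices of the ascending $i$-moves from a given state form a coset of a connected algebraic group. If $e=0$, the group is $SL_2(k)$. If $e>0$, it consists of the upper triangular matrices with constant diagonal and upper right entry in $R_e$.

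Let $\xi'$ be obtained from $\xi$ by a general ascending $i$-move. We claim that for every pair $\nu^+>\nu^-=s_i\nu^+$,
$$\kappa_{\xi'}(\nu^+)\ge m,\qquad\kappa_{\xi'}(\nu^-)\ge m+1,\qquad\text{where }m=\min\{\kappa_\xi(\nu^+),\kappa_\xi(\nu^-)\}.\tag{8}$$
By Lemma 1, the union of the two strata does not change. At any $x\ne0$, the first row of the matrix takes infinitely many values in $\mathbb P^1$ as the move varies. Choose one point on each irreducible component of the two old strata. For a general move, the $\nu^+$-coordinate of $\xi'$ is nonzero at all these points. This proves (8). Strata with $s_i\nu=\nu$ do not change.

**Step 2: a measure of progress.** Fix $0\le j<c$ and put $\Sigma_0=\{\epsilon_1,\dots,\epsilon_{j+1}\}$. Let $\Sigma\supset\Sigma_0$ be a finite subset of $\mathcal O$ that is upward closed for $\le$. Define
$$\rho(\nu)=\begin{cases}\min(|\nu|,j)&\text{if }\nu\in\Sigma,\\ j+1&\text{if }\nu\notin\Sigma.\end{cases}$$
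Let $\mathcal C(\Sigma)$ be the class of states with $\kappa_\xi\ge\rho$. It contains all good states. The class $\mathcal C(\Sigma_0)$ consists of the $(j+1)$-good states. Any finite set of $j$-good states lies in some $\mathcal C(\Sigma)$.

For every pair as in (8), we have $\rho(\nu^+)\le\rho(\nu^-)\le\rho(\nu^+)+1$. So general ascending moves, at any vertex, preserve $\mathcal C(\Sigma)$.

Suppose $\Sigma\ne\Sigma_0$. Choose a minimal element $\nu$ of $\Sigma\setminus\Sigma_0$ and a vertex $i$ with $\nu(i)<0$. The set $\Sigma\setminus\{\nu\}$ is upward closed, and $\rho(\nu)=\rho(s_i\nu)=j$. By (8), a general ascending $i$-move takes any state of $\mathcal C(\Sigma)$ into
$$\mathcal C'=\mathcal C(\Sigma\setminus\{\nu\}).$$

It now suffices to replace a path in $\mathcal C(\Sigma)$ with good endpoints by a path in $\mathcal C'$ with the same endpoints. Repeating this reduces $\Sigma$ to $\Sigma_0$. Doing so for $j=0,\dots,c-1$ proves the proposition.

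**Step 3: replacing an edge.** Call two states *$i$-neighbours* if they differ by an $i$-move. Let $\xi,\eta\in\mathcal C(\Sigma)$ differ by a move at a vertex $h$. We claim that some $i$-neighbour of $\xi$ is joined to some $i$-neighbour of $\eta$ by a path in $\mathcal C'$.

If $h=i$, one general ascending $i$-move from $\xi$ gives a common $i$-neighbour in $\mathcal C'$.

Let $h\ne i$. The two vertices give a group $SL_3$ or $SL_2\times SL_2$. The degree functions of $\xi$ and $\eta$ lie in one $\langle s_i,s_h\rangle$-orbit. This orbit has a unique member $\delta^*$ whose slopes at $i$ and $h$ are both nonnegative.

Let $\mathcal H$ be the algebraic group of matrices over $R$, in this rank two group, that are homogeneous from $\delta^*$ to itself. They are block upper triangular, with constant diagonal blocks. The group $\mathcal H$ is generated by its two connected subgroups $\mathcal H_i$ and $\mathcal H_h$ of $i$-moves and $h$-moves. Indeed, in the case of $SL_3$, the corner entries are obtained from commutators, because $R_{e+e'}=R_eR_{e'}$ for $e,e'\ge0$. Consequently $\mathcal H$ is connected and equals a finite alternating product of $\mathcal H_i$ and $\mathcal H_h$ [Hum, §7.5].

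The matrices that are homogeneous from the degree function of $\xi$ to $\delta^*$ form a coset $\mathcal M$ of $\mathcal H$. In particular $\mathcal M$ is irreducible.

Consider all sequences of ascending moves from $\xi$ at the vertices $i,h,i,h,\dots$, of a fixed large length. After three moves the degree function is $\delta^*$. These sequences form an irreducible variety, and multiplication maps it onto $\mathcal M$.

Now consider those sequences in which every state after $\xi$ lies in $\mathcal C'$. They form a constructible set, since only finitely many weights occur and fibre dimension is constructible. This set is dense, by Step 2 applied to one move at a time. Its image therefore contains a dense open subset of $\mathcal M$.

The same argument applies to $\eta$. Composing with the given move from $\xi$ to $\eta$ yields a second dense open subset of $\mathcal M$. The two open subsets meet. So there are two such sequences, one from $\xi$ and one from $\eta$, that end at the same state. Together they give the required path.

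**Step 4: joining the pieces.** Apply Step 3 to every edge of the given path. Any two $i$-neighbours of one state are $i$-neighbours of each other, so the resulting paths can be concatenated within $\mathcal C'$. The two endpoints are good, so they lie in $\mathcal C'$ and can be attached by $i$-moves. ∎

*Proof of Theorem B.* Let $L\subset R$ be a homogeneous licci ideal of height $c$. By Proposition 9, $L=I(\xi)$ for a state $\xi$ over $R$. By Lemma 5(b), we may assume that $p_1,\dots,p_c$ is a homogeneous regular sequence, so that $\xi$ is good.

By definition, $\xi$ is joined by a path to a state $(v,\delta_0)$. That state is good, because all its ideals are unit ideals. By Proposition 11, the two are joined by a path of good states.

Along this path, a move at a vertex other than $z$ preserves $I$, and a move at $z$ preserves $J$. At every state, Lemma 5(a) shows that $I$ and $J$ are linked by the forms $p_1,\dots,p_c$. We thus obtain a chain of homogeneous links from $L$ to the unit ideal. The ideal just before the first unit ideal in this chain is a complete intersection. ∎
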